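\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\p}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Sl}{\mathbf S}
\newcommand{\cc}{\mathsf c}
\newcommand{\CE}{\mathcal E}
\newcommand{\CB}{\mathcal B}
\newcommand{\CG}{\mathcal G}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\Var}{\operatorname{Var}}

\title{The Eden model on random triangulations:\\ Gaussian fluctuations and localization of geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give independent exponential lengths to the dual edges of a uniform triangulation of the sphere with $n$ vertices. Curien and Le Gall showed that the resulting first-passage (Eden) distance is $2\sqrt3$ times the graph distance, up to an error $o(n^{1/4})$. We determine the size and the law of this error. For all pairs of points it is at most the square root of their distance, up to a power of $\log n$. For two typical points it satisfies a central limit theorem with non-zero variance proportional to their distance. The fluctuation exponent is therefore $1/2$, in contrast with the value $1/3$ predicted on Euclidean lattices. We also show that the Eden geodesic passes within distance $n^{\epsilon}$ of almost all vertices of a graph geodesic.
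\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The Eden model is the growth of balls in first-passage percolation with exponential edge lengths. On $\mathbf Z^2$ the passage time over distance $r$ is linear in $r$ to first order. It is conjectured to fluctuate on the scale $r^{1/3}$ with a non-Gaussian law, while geodesics wander on the scale $r^{2/3}$. See \cite{ADH} for a survey.

Miller and Sheffield proposed to run the Eden model on a random surface. It was their discrete model for the quantum Loewner evolution $\mathrm{QLE}(8/3,0)$ \cite{MS1}, which they later showed to be the growth of metric balls in the Brownian map \cite{MS2}. They asked whether Eden clusters on a random planar map are close to graph distance balls \cite[Question 9.14]{MS1}. Curien and Le Gall \cite{CLG} proved this for triangulations, with the time constant $2\sqrt3$ conjectured by Ambj{\o}rn and Budd \cite{AB}. Leh\'ericy \cite{Leh} proved first-order results for first-passage percolation on quadrangulations and general maps.

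These theorems rest on subadditivity and give no rate of convergence. To our knowledge, neither the order of the fluctuations nor their law has been determined for first-passage percolation on any of these maps. The separate laws of the Eden distance and the graph distance are explicit \cite{AB,BG}, but this says nothing about their difference. We settle both questions for the Eden model on triangulations. Diffusive fluctuations are known in geometries where geodesics have little room, such as thin cylinders \cite{CD} and hyperbolic groups \cite{BM}. Here it is the roughness of the surface that confines them.

\subsection{Main results}

Triangulations may have loops and multiple edges. Under $\p_n$, let $M$ be a uniform rooted triangulation of the sphere with $n$ vertices, with root face $f_0$ and root vertex $u$. Let $v$ be a uniform vertex of $M$, and let $(\omega_e)$ be independent exponential lengths of mean one on the dual edges. We write $d$ for the graph distance on vertices and $D$ for the first-passage distance on faces. Both are extended to vertices and faces by minimizing over incident ones. Set
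\[ \cc=2\sqrt3 .\]

\begin{theorem}\label{thm:conc}
There is a constant $C$ such that for every $k$, with $\p_n$-probability $1-O(n^{-k})$,
\[ |D(f,x)-\cc\, d(f,x)|\le(\log n)^C\sqrt{1+d(f,x)}\quad\text{for all faces $f$ and vertices $x$.}\]
\end{theorem}

The proof does not use \cite{CLG}, and it recovers the value of $\cc$. Our main result shows that the square root is the right order.

\begin{theorem}\label{thm:clt}
There is a constant $\sigma\in(0,\infty)$ such that under $\p_n$,
\[ \left(\frac{d(u,v)}{n^{1/4}},\ \frac{D(f_0,v)-\cc\, d(u,v)}{\sqrt{d(u,v)}}\right)\longrightarrow(\Delta,\sigma\mathcal N)\quad\text{in law,}\]
where $\Delta>0$ is the usual Brownian map limit of the first coordinate and $\mathcal N$ is an independent standard Gaussian.
\end{theorem}

In particular, the largest discrepancy between $D$ and $\cc\,d$ on $M$ is $n^{1/8+o(1)}$ in probability. The geometric reason for Theorem~\ref{thm:clt} is the following.

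\begin{theorem}\label{thm:loc}
Let $\gamma$ be the leftmost graph geodesic from the root corner to $v$, and let $\pi$ be the Eden geodesic from $f_0$ to $v$. For every $\epsilon>0$ there is $\theta>0$ such that, with $\p_n$-probability tending to one, all but $n^{1/4-\theta}$ vertices of $\gamma$ are within graph distance $n^\epsilon$ of $\pi$.
\end{theorem}

\subsection{Outline}

Section~\ref{sec:prelim} recalls slices and peeling and proves two crude estimates. Theorem~\ref{thm:conc} is proved in Section~\ref{sec:conc}, Theorem~\ref{thm:loc} in Section~\ref{sec:loc}, and Theorem~\ref{thm:clt} in Section~\ref{sec:clt}. Section~\ref{sec:open} lists some questions that we leave open.

\subsection{Strategy}

We follow the idea by which \cite{MS2} identifies Eden growth with metric growth in the continuum. The two sides of a growth front are independent given its length, so one may cut along the front and reglue without changing the law. In the reverse direction the surface splits into metric bands, the boundary lengths between geodesics form a branching process, and two competing notions of geodesic can be compared band by band. We use both structures in the discrete model and keep track of the errors.

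\subsubsection{Strategy for concentration}

Let $H_t$ be the graph distance from $v$ to the Eden cluster at time $t$. The distances to $v$ along the front form a random walk bridge, and $H_t$ drops at a rate governed by the number of flat steps at its minimum. The mean rate is close to $1/\cc$. We must show that it stays close to $1/\cc$ when the law is tilted by a slowly varying function of $d(u,v)-H_t$. To do so we reglue the unexplored region, changing only steps near the minimum of the bridge. Such a change affects $d(u,v)-H_t$ by at most $2$.

\subsubsection{Strategy for the central limit theorem}

By Theorem~\ref{thm:conc}, over most stretches of length $s$ the path $\pi$ loses only about $\sqrt s$ against a graph geodesic. Such near-geodesics stay close to true ones, and iterating over scales gives Theorem~\ref{thm:loc}. The passage time is then nearly a sum of passage times across bands along $\gamma$. Reshuffling the slices in each band makes these terms independent, even at fixed $n$. The band decomposition is a version of Krikun's skeleton \cite{Kri}, which is also the tool of \cite{CLG}.

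\section{Preliminaries}\label{sec:prelim}

\subsection{Boltzmann triangulations}

Let $q=432^{-1/4}$ be the critical weight per triangle. Let $\p$ be the probability measure on rooted triangulations $M$ with a marked vertex $v$ that is proportional to $q^{\#\text{faces}}$, together with the lengths $\omega$. If $V$ is the number of vertices, then $\p_n=\p[\,\cdot\mid V=n]$ and $\p[V=n]\asymp n^{-3/2}$ (see \cite[Section 2.1]{CLG}).

We write $A\lesssim B$ if $A\le(\log n)^CB$ for a constant $C$. An event holds \emph{with overwhelming probability} (w.o.p.) if $\p[\text{it fails},\,V\le n]$ decays faster than any power of $n$. It then also holds under $\p_n$ outside a set of such small probability. The weight of $M$ does not depend on the root or on $v$. Hence a statement about $(f_0,v)$ that holds w.o.p.\ holds w.o.p.\ for all pairs at once.

We put $r=d(u,v)$ and call $r-d(x,v)$ the \emph{level} of the vertex $x$. The vertex of $\gamma$ at level $j$ is $\gamma_j$. We use two facts about the scaling limit under $\p_n$. First, $r/n^{1/4}$ converges in law to a positive variable \cite{MW}. Second, $(M,n^{-1/4}d)$ converges in the Gromov--Hausdorff sense to a multiple of the Brownian map \cite{LG}, which is homeomorphic to the sphere \cite{LGP}. By the first fact, the event
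\[ \CE=\{n^{1/4}/\log n\le r\le n^{1/4}\log n\}\]
has $\p_n$-probability tending to one.

\subsection{Slices}

We recall the slice decomposition of Bouttier and Guitter \cite{BG}; see also \cite{Bou}. A \emph{slice} is a triangulated disk bounded by an oriented \emph{base} edge and by two geodesic \emph{sides}, which run from the ends of the base and meet only at an \emph{apex}. The right side is the unique geodesic between its ends. The slice is \emph{down} if the base points towards the apex, and \emph{flat} if its ends are equidistant from the apex. Its \emph{depth} is the distance from the start of the base to the apex. Inside a slice, the level of a vertex is the depth minus its distance to the apex. A single edge is the trivial down slice. With weight $q$ per triangle, the down and flat slices have total weights
\[ R=\sqrt3,\qquad S=(1-1/\sqrt3)/(2q).\]
We write $\Sl$ for the resulting law on down slices. The facts we need are these.

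\begin{itemize}
\item[(S1)] Cut a pointed triangulation with a (not necessarily simple) boundary of length $p$ along the leftmost geodesics from its boundary corners to $v$. This is a bijection onto words in $\{\text{up},\text{flat},\text{down}\}^p$ of total displacement zero, with a flat slice on each flat step and a down slice on each down step. The word lists the increments of the distance to $v$ along the boundary. Under the Boltzmann law the slices are independent given the word, and the word has weight $a^{\#\text{flat}}$, where $a=S/\sqrt R$.
\item[(S2)] A non-trivial slice consists of the triangle on its base and of smaller slices on the other two edges of that triangle. This gives $R=1+2qRS$ and $S=q(S^2+2R)$. In particular, in a flat slice the third vertex of the first triangle is closer to the apex than the base with probability $qR/S$.
\item[(S3)] $\Sl[\dep\ge j]=j^{-2}$ for all $j\ge1$. This is the critical case of the two-point function of triangulations in \cite{BG}.
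\item[(S4)] Gluing the left side of a non-trivial down slice to its base and right side gives a pointed triangulation whose root edge points towards $v$. This is a bijection, so the law of the glued map is at most a constant times $\p$.
\end{itemize}

The slices on an arc of consecutive steps, glued side by side, form a \emph{fan}. A fan has two geodesic sides, which run from its end corners to its apex. By (S1) with $p=3$, the map $M$ cut along $\gamma$ and with $f_0$ removed is a fan.

Iterating (S2) gives a tree of \emph{sub-slices}. For $j\ge1$, \emph{generation $j$} consists of the maximal down sub-slices whose base starts at level $j$. A triangle spans at most two levels, so every face outside generation $j$ has all its vertices at levels at most $j+1$. Below that level the slices of generation $j$ are glued side by side, and their boundaries lie at levels at least $j$. Given the faces outside generation $j$, these slices are independent with law $\Sl$.

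Thus the generation sizes form a Galton--Watson process, which dies out at generation $r$. Let $g_j$ be the generating function of the size of generation $j$ under $\Sl$. By (S3), $g_j(1-k^{-2})=1-(j+k)^{-2}$ for integers $k\ge1$. By convexity,
\begin{equation}\label{eq:gf}
g_j'(1-k^{-2})\le C(k/j)^3 .
\end{equation}

The \emph{cell} of a down sub-slice consists of its first triangle and of the first triangles of the flat sub-slices reached from it without meeting another down sub-slice. Since $2qS<1$, the number of triangles in a cell has an exponential tail. The same holds for the corresponding part of a flat slice. In particular, the depth of a flat slice exceeds $j$ with probability $O(j^{-2})$.

\subsection{Eden growth}

Grow the $D$-ball from $f_0$ by consuming each dual edge at unit speed from each of its discovered ends. Fill in every unexplored component that does not contain $v$. At time $t$ this gives an explored \emph{hull} and an unexplored \emph{hole}. The hole is a pointed triangulation with a boundary, of length $p_t$ say. It is glued to the hull along this boundary.

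This is the peeling process of \cite{Bud}; see \cite{BC} for its relation to exponential lengths. It has two properties. Given $M$ and the past, each boundary edge of the hole is peeled at rate one. Under $\p$, given the hull and its history, the hole has the Boltzmann law of (S1) with $p=p_t$.

Let $T$ be the time at which $p_t$ hits zero, so that the hole is reduced to $v$. Let $H_t$ be the distance from $v$ to the boundary of the hole. The \emph{height} of a vertex of the hole is its distance to $v$ inside the hole, minus $H_t$. So the boundary word has minimum height zero.

\subsection{Volume and perimeter bounds}

\begin{lemma}\label{lem:vol}
W.o.p.\ all $\omega_e$ are at most $\log^2n$, and every $d$-ball of radius $w\ge0$ meets $\lesssim(1+w)^5$ faces.
\end{lemma}

\begin{proof}
The first claim is clear. For the second we may center the ball at $v$. W.o.p.\ all cells have $\lesssim1$ faces. It therefore suffices to show that, for each $j\ge r-w-2$, there are $\lesssim(1+w)^4$ down sub-slices based at level $j$.

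For fixed $j$, these sub-slices form a Galton--Watson forest under inclusion. Explore it depth first. The number of discovered but unexplored slices is a non-degenerate random walk, and these slices are independent with law $\Sl$. Put $k=(w+3)^2\log^2n$. If the walk ever exceeds $k$, then by (S3), w.o.p.\ one of these slices has depth greater than $w+2$, so that $j<r-w-2$. On the other hand, w.o.p.\ the walk does not stay in $[1,k]$ for $k^2\log^2n$ steps. A union bound over $j$ and $w$ finishes the proof.
\end{proof}

In particular all degrees are $\lesssim1$ w.o.p. It follows that $D\lesssim1+d$, that $|T-D(f_0,v)|\lesssim1$, and that the choice of a face incident to a vertex changes $D$ by $\lesssim1$. Also, each boundary vertex $y$ of the hole at time $t$ is next to a dual edge that is being consumed, so
\begin{equation}\label{eq:front}
|D(f_0,y)-t|\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:perim}
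W.o.p., for all $x\ge1$ the set $\{t<T:p_t\le x^2\}$ has Lebesgue measure $\lesssim x$. In particular $\int_0^Tdt/p_t\lesssim1$.
\end{lemma}

\begin{proof}
At a stopping time with $p_t\le x^2$, with conditional probability at least $1/2$ all slices of the hole have depth at most $Cx$. In that case $H_t\le Cx$. On the event of Lemma~\ref{lem:vol}, the process then ends within time $x(\log n)^{C'}$. So w.o.p.\ there are at most $\log^2n$ successive such stopping times that are this far apart. The second claim follows by summing over dyadic $x$.
\end{proof}

\section{Concentration of the Eden distance}\label{sec:conc}

In this section we prove Theorem~\ref{thm:conc}. Put $F_t=d(u,v)-H_t$. Peeling an edge lowers $H_t$, by exactly one, if and only if the edge is a flat step at height zero and the third vertex of its triangle has height $-1$. Let $\rho_t$ be the number of such edges. Then $F_t$ increases by one at rate $\rho_t$. The main step is to show that $\rho_t$ may be replaced by $1/\cc$.

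\begin{proposition}\label{prop:drift}
Condition on a hull with perimeter $p\in[1,6n]$. Let $\varphi\colon\mathbf R\to(0,e^{\log^2n}]$ be such that $\log\varphi$ is $\varepsilon$-Lipschitz, with $\varepsilon\le1$. For large $n$ and $\Lambda=\log^{13}n$,
\[ \big|\E[\rho\,\varphi(F)]-\cc^{-1}\E[\varphi(F)]\big|\le\Lambda(\varepsilon+1/p)\,\E[\varphi(F)]+n^{-10}.\]
\end{proposition}

We need a geometric lemma and a lemma about bridges.

\subsection{Surgery near the closest point}

Call a step of the boundary word \emph{low} if both its ends have height at most $1$.

\begin{lemma}\label{lem:surgery}
Fix the hull. Suppose that two holes have the same steps and slices outside a set $I$ of one or two positions, and that the steps in $I$ are low in both holes. Then the two values of $F$ differ by at most $2$.
\end{lemma}

\begin{proof}
The complement of $I$ consists of one or two arcs, each possibly reduced to a corner. Let $G$ be the graph obtained by gluing the fans of these arcs to the hull, and let $\Sigma$ be the set of vertices on their sides. Both are the same for the two holes. Writing $\mathrm{ht}$ for height, we claim that
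\begin{equation}\label{eq:Fstar}
F^*-1\le F\le F^*,\qquad\text{where}\quad F^*=\min_{z\in\Sigma}\big(d_G(u,z)+\mathrm{ht}(z)\big).
\end{equation}
The upper bound is the triangle inequality.

For the lower bound, note that $M$ is obtained from $G$ by identifying vertices of $\Sigma$ and attaching further material at $\Sigma$ only. Moreover $v$ is in $\Sigma$ or outside $G$. So a geodesic from $u$ to $v$ has a first vertex $z$ in $\Sigma$, and up to $z$ it is a path in $G$. Let $b$ be the corner at the top of the side that contains $z$. Then $d(b,v)\ge H$ and $d(b,z)\le\mathrm{ht}(b)-\mathrm{ht}(z)\le1-\mathrm{ht}(z)$. Hence $d(z,v)\ge H+\mathrm{ht}(z)-1$, which proves \eqref{eq:Fstar}.

The end corners of the fans have height $0$ or $1$ in both holes. So the heights on $\Sigma$, and with them $F^*$, differ by at most $1$ between the two holes.
\end{proof}

\subsection{Flat steps at the minimum of a bridge}

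Let $\mathsf w$ be the boundary word, read cyclically, and let $N$ be its number of flat steps at height zero. A \emph{Motzkin path} is a possibly empty word that ends at its starting height and never goes below it. An \emph{arch} is an up step, followed by a Motzkin path and a down step. The word $\mathsf w$ is a cyclic sequence of arches and flat steps based at height zero. To \emph{flatten} such an arch is to replace its first and last steps by flat steps. This moves no step to a new position.

\begin{lemma}\label{lem:bridge}
Let $1\le p\le6n$. Let $\Phi$ be a function of $\mathsf w$ with values in $(0,e^{\log^2n}]$, such that flattening an arch based at height zero changes $\log\Phi$ by at most $2\varepsilon$. Then for large $n$,
\[ \big|\E[N\Phi]-a\,\E[\Phi]\big|\le(\log n)^{12.5}(\varepsilon+1/p)\,\E[\Phi]+n^{-11}.\]
\end{lemma}

\begin{proof}
Let $m=\lceil\log^2n\rceil$. At each visit to a given pair of consecutive heights, a random walk has a positive chance of going below both within two steps. So the words with more than $\log^5n$ low steps have probability at most $e^{-c\log^5n}$. All sums below give a word a multiplicity of at most $e^{C\log^3n}$. These words therefore contribute negligible additive errors, which we omit from the notation. Put $\zeta=m(\varepsilon+p^{-1}\log^5n)$. We may assume that $\zeta$ is smaller than a fixed small constant, since otherwise the lemma follows from $N\le\log^5n$.

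For $i\ge1$ and $j\ge1$, consider all ways to write $\mathsf w$ cyclically as
\[ \mathsf A\ \mathsf M_0\ \circ^{i}\ \mathsf M_1\circ\mathsf M_2\circ\cdots\circ\mathsf M_j .\]
Here $\mathsf A$ is an arch based at height zero with one marked step, the $\mathsf M_l$ are Motzkin paths, each $\circ$ is a flat step, and $\circ^i$ is a run of $i$ flat steps. Let $W_i(j)$ be the expectation of $\Phi\,a^{-(i+j-1)}$ times the number of such decompositions. In effect the displayed flat steps have weight $1$, like up and down steps. Also put
\[ U_k=\E\Big[(p-N)\tbinom N{k-1}a^{1-k}\,\Phi\Big],\qquad k\ge1 .\]
Then $U_k$ counts the decompositions $\mathsf A\,\mathsf M_1\circ\cdots\circ\mathsf M_k$ in the same way, and $W_1(j)=U_{j+1}$. We will show that $U_1$ is close to $U_2$.

\emph{Step 1: opening the marked arch.} Unless the marked step is low, $\mathsf A$ can be written uniquely as up, $\mathsf M'$, $\mathsf A'$, $\mathsf M''$, down, where the arch $\mathsf A'$ contains the mark. Flattening $\mathsf A$ gives the cyclic word
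\[ \mathsf A'\,\mathsf M''\circ\mathsf M_1\circ\cdots\circ\mathsf M_k\circ\mathsf M'.\]
Every term of $U_{k+2}$ arises exactly once in this way. For a given word, the fraction of marks that are low is $O(p^{-1}\log^5n)$. Iterating, we find for $k\le7m$ that
\begin{equation}\label{eq:parity}
U_k=(1+O(\zeta))\,U_1\ \ (k\text{ odd}),\qquad U_k=(1+O(\zeta))\,U_2\ \ (k\text{ even}).
\end{equation}

\emph{Step 2: the first step of $\mathsf M_1$.} The path $\mathsf M_1$ is empty, or it begins with a flat step, or it begins with an arch. In the last case flatten that arch. For $j\ge2$ this gives
\[ W_i(j)=e^{O(\varepsilon)}\big(W_{i+1}(j-1)+aW_{i+1}(j)+W_{i+1}(j+1)\big).\]
Let $\kappa$ be the law at time $m$ of the walk whose steps $-1,0,1$ have probabilities proportional to $1,a,1$. Put $Z(j)=(a+2)^mW_{m+1}(j)$. Then
\begin{equation}\label{eq:heat}
U_{j+1}=(1+O(\zeta))\,(\kappa*Z)(j)\qquad\text{for }j>m .
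\end{equation}
Since $\kappa(0)\ge c/\sqrt m$, we get $Z(j)\le C\sqrt m\,(U_1+U_2)$ for $2m\le j\le6m$.

\emph{Step 3: removing the parity.} Consider $\sum_l(-1)^l\kappa(l)\,U_{4m+1+l}$. The law $\kappa$ gives each parity mass $\frac12+O(e^{-cm})$. So by \eqref{eq:parity} the sum equals $\frac12(U_1-U_2)+O(\zeta)(U_1+U_2)$. By \eqref{eq:heat} it also equals
\[ \sum_{|j|\le2m}Z(4m+j)\sum_l(-1)^l\kappa(l)\kappa(j-l)+O(\zeta)(U_1+U_2).\]
The inner sum is a Fourier coefficient of $\hat\kappa(\xi)\hat\kappa(\xi+\pi)$, and
\[ |\hat\kappa(\xi)\hat\kappa(\xi+\pi)|=\left(\frac{|a^2-4\cos^2\xi|}{(a+2)^2}\right)^m\le e^{-cm}.\]
Hence $|U_1-U_2|\le C\zeta\,(U_1+U_2)$. Finally $U_1=\E[(p-N)\Phi]$ and $U_2=a^{-1}\E[(p-N)N\Phi]$. Since $N\le\log^5n$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
Let $\Phi(\mathsf w)=\E[\varphi(F)\mid\mathsf w]$. By Lemma~\ref{lem:surgery}, $\Phi$ satisfies the hypothesis of Lemma~\ref{lem:bridge}. Also by Lemma~\ref{lem:surgery}, resampling the slice on one flat step at height zero changes $\varphi(F)$ by a factor $e^{O(\varepsilon)}$. So (S2) gives
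\[ \E[\rho\,\varphi(F)\mid\mathsf w]=e^{O(\varepsilon)}\,(qR/S)\,N\,\Phi(\mathsf w).\]
Now apply Lemma~\ref{lem:bridge}, and note that $a\,qR/S=q\sqrt R=1/\cc$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conc}}

Fix a sign $\iota\in\{\pm1\}$ and a scale $s\ge\Lambda^2$. Let $\tau$ be the first time that $p_t\notin[1,6n]$. On $\{V\le n\}$ we have $\tau=T$. Define
\[ \xi_t=\iota\,(F_t-t/\cc)-2\Lambda\int_0^t\frac{dt'}{p_{t'}},\qquad\varphi(x)=\exp\big(\min(x/\sqrt s,\log^2n)\big),\qquad\psi(x)=\int_{-\infty}^x\varphi .\]
Then $\psi\ge\sqrt s\,\varphi$ and $\psi(x+\iota)-\psi(x)=\iota\varphi(x)(1+O(s^{-1/2}))$. By Dynkin's formula,
\[ \frac d{dt}\E[\psi(\xi_{t\wedge\tau})]=\E\Big[\mathbf 1_{t<\tau}\Big(\iota\rho_t\big(1+O(s^{-1/2})\big)-\frac\iota\cc-\frac{2\Lambda}{p_t}\Big)\varphi(\xi_t)\Big].\]
Given the hull and its history, $\xi_t-\iota F_t$ is a constant. So Proposition~\ref{prop:drift} applies with $\varepsilon=s^{-1/2}$. The terms in $1/p_t$ have a non-positive sum, and we obtain
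\[ \frac d{dt}\E[\psi(\xi_{t\wedge\tau})]\le\frac{C\Lambda}s\,\E[\psi(\xi_{t\wedge\tau})]+2n^{-10}.\]
Since $F_0\in\{0,1\}$, it follows that $\E[\psi(\xi_{t\wedge\tau})]\le C\sqrt s$ at $t=s/\Lambda$. By Markov's inequality, $\xi_{t\wedge\tau}\le\sqrt s\log^2n$ w.o.p.\ at this time $t$.

Apply this with both signs and with all dyadic $s\le n^2$. Then use the smallest admissible $s$ with $s/\Lambda\ge T$. Since $F_T=d(u,v)$, Lemma~\ref{lem:perim} gives $|d(u,v)-T/\cc|\lesssim\sqrt{1+T}$ w.o.p. As $T\lesssim1+d(u,v)$ and $|T-D(f_0,v)|\lesssim1$, we conclude that w.o.p.
\begin{equation}\label{eq:conc}
|D-\cc\,d|\lesssim\sqrt{1+d}
\end{equation}
for the pair $(f_0,v)$, and hence for all pairs. \qed

\section{Localization of Eden geodesics}\label{sec:loc}

For $0\le j\le r$, let $y_j$ be a vertex of level $j$ on the first face of $\pi$ that has one, and let $\tau_j$ be the $D$-distance from $f_0$ to that face. The sequence $(\tau_j)$ is non-decreasing. Put
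\[ \CB(w)=\{j:d(y_j,\gamma_j)>w\}.\]
Theorem~\ref{thm:loc} follows from the next statement by Markov's inequality.

\begin{proposition}\label{prop:loc}
For every $\epsilon>0$ there is $\theta>0$ such that $\E_n[\,|\CB(n^\epsilon)|\,;\CE]\le n^{1/4-\theta}$ for large $n$.
\end{proposition}

The proof uses two estimates on the graph distance alone. Throughout this section $s$ is an integer with $n^\epsilon\le s\le n$, so that powers of $\log n$ are negligible against powers of $s$.

\subsection{Near-geodesics}

The \emph{gap} of a vertex $x$ is $d(u,x)+d(x,v)-d(u,v)$. A level is \emph{$s$-loose} if it contains two vertices with gap at most $s^{0.51}$ whose distance exceeds $s^{0.55}$.

\begin{lemma}\label{lem:loose}
Let $\CV$ be $\{V=n\}$ or $\{V\le n\}$, and let $j_0\in\{0,s\}$. Then
\[ \E\big[\#\{s\text{-loose levels in }[j_0,2s]\};\CV\big]\lesssim s^{0.98}\,\p[\CV,\ r\ge j_0/2]+n^{-10}.\]
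\end{lemma}

\begin{proof}
Put $g=s^{0.51}$. Let $B_t$ be the event that $t<T$ and that two boundary corners of the hole with height at most $2g$ are more than $s^{0.55}/2$ apart.

We first show that w.o.p., if $j\le\min(2s,r-g)$ is loose, then $B_t$ holds for all $t\in[\cc j,\cc j+1]$. By \eqref{eq:conc} we have $t<T$. By \eqref{eq:front} and \eqref{eq:conc}, each boundary vertex $y$ has $|d(u,y)-j|\lesssim\sqrt s$. In particular $d(u,v)-H_t-j\lesssim\sqrt s$. Let $x$ have level $j$ and gap at most $g$. Follow a shortest path from $v$ to $u$ through $x$, and let $y$ be its first boundary vertex. This path has length at least $H_t+\mathrm{ht}(y)+d(y,u)$ and at most $d(u,v)+g$. So $\mathrm{ht}(y)\le2g$. Both $x$ and $y$ lie at a position $j+O(g)$ along the path, counted from $u$, so $d(x,y)=O(g)$. Applying this to both vertices that make $j$ loose proves the claim.

By Lemma~\ref{lem:perim}, the times with $p_t<s^{1.1}$ have total length $\lesssim s^{0.55}$. Fix $t$ and suppose that $p=p_t\ge s^{1.1}$. Condition on the hull and on the unordered collection of steps of the hole, with their slices. This determines $V$, and the order of the steps is uniform. W.o.p.\ the number $k$ of down steps is at least $cp$, and the number of slices deeper than $b=s^{0.545}$ is $\lesssim1+p/b^2$. We show that then $B_t$ has conditional probability $\lesssim s^{-0.02}$.

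The non-flat steps form a uniform $\pm1$ bridge of length $2k$. Put $L=s^{1.06}$. Seen from a minimum, the law of this bridge is at most twice that of a uniform Dyck path. Such a path has height at most $4g$ at time $l$ with probability at most $Cg^3\min(l,2k-l)^{-3/2}$. So the expected number of these times in $[L/2,2k-L/2]$ is at most $Cg^3/\sqrt L$. Except with superpolynomially small probability, every visit to height at most $2g$ is surrounded by $\gtrsim g^2$ consecutive such times. Thus, except with probability $\lesssim g/\sqrt L=s^{-0.02}$, all corners of height at most $2g$ lie within $L$ non-flat steps of a chosen minimum.

By exchangeability, a given slice lies in this arc with probability $O(L/k)$. So the arc carries no slice deeper than $b$, except with probability $\lesssim L/p+L/b^2\le s^{-0.02}$. In that case the leftmost geodesics from any two corners of the arc merge above height $-b$. Two such corners of height at most $2g$ are then within distance $4g+2b<s^{0.55}/2$.

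To finish, integrate over $t\in[\cc j_0,2\cc s+1]$. Note that $T>\cc j_0$ implies $r\ge j_0/2$ w.o.p., by \eqref{eq:conc}.
\end{proof}

\subsection{Width of slices}

A \emph{crossing} of a slice is a path inside it from one side to the other.

\begin{lemma}\label{lem:width}
There is a constant $C$ such that for $C\le w\le l/C$,
\[ \Sl\big[\text{some crossing of length at most $w$ meets a level in }[l,\dep-l]\big]\le Cw^2/l^4 .\]
\end{lemma}

\begin{proof}
Call a down slice a \emph{barrier} if its depth is at least $2Kw$ and no crossing of length at most $w$ meets a level in $[Kw/2,3Kw/2]$. We claim that for a suitable constant $K\ge4$ and all large $w$,
\begin{equation}\label{eq:barrier}
\Sl[\text{barrier}]\ge cw^{-2}.
\end{equation}
In the glued map of (S4), such a crossing closes up into a loop of length at most $2w$. This loop separates $u$ from $v$ and is at distance at least $Kw/2-2w$ from both. Consider glued maps with a number of vertices between $(Kw/\alpha)^4$ and $2(Kw/\alpha)^4$. For small $\alpha$, most of them have $d(u,v)\ge2Kw$. For large $K$, most of them have no such loop, since otherwise the Brownian map would have a cut point with positive probability. These sizes have total $\Sl$-probability of order $w^{-2}$, which proves \eqref{eq:barrier}.

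Now suppose that a crossing of length at most $w$ meets a level $j'\in[l,\dep-l]$. Choose a multiple $j$ of $w$ with $j'-j\in[Kw,Kw+w)$. The crossing lies in generation $j$, so it crosses every slice of that generation with depth at least $2Kw$. Hence generation $j$ contains no barrier, but it does contain a slice of depth at least $l$. By \eqref{eq:gf}, \eqref{eq:barrier} and (S3), this has probability at most
\[ g_j'(1-cw^{-2})\,l^{-2}\le C(w/j)^3\,l^{-2}.\]
Sum over the multiples $j\ge l/2$ of $w$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:loc}}

We work on $\CE$ and put $s_0=\lceil n^{1/4}\log n\rceil$. The vertices $y_j$ lie on an Eden geodesic, so by \eqref{eq:conc} their gaps are $\lesssim\sqrt r$. The vertices $\gamma_j$ have gap zero. So every level in $\CB(s_0^{0.55})$ is $s_0$-loose, and Lemma~\ref{lem:loose} gives
\begin{equation}\label{eq:start}
\E_n[\,|\CB(s_0^{0.55})|\,;\CE]\lesssim s_0^{0.98}.
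\end{equation}
We will show that if $n^\epsilon\le s\le n^{0.21}$ and $w=s^{2/3}$, then w.o.p.\ on $\CE$,
\begin{equation}\label{eq:iterate}
|\CB(2s^{0.55})\setminus\CB(w)|\lesssim s_0s^{-0.005}+\sqrt{s_0s}.
\end{equation}
Start from \eqref{eq:start} and apply \eqref{eq:iterate} repeatedly. Each application multiplies the exponent of the radius by $0.825$. After a bounded number of applications the radius is below $n^\epsilon$, which proves the proposition. It remains to prove \eqref{eq:iterate}.

\emph{Step 1: $\pi$ is efficient on most stretches.} Let $e_k=\tau_{(k+1)s}-\tau_{ks}-\cc s$. By \eqref{eq:conc} we have $-e_k\lesssim\sqrt s$ and $\sum_ke_k\lesssim\sqrt r$. Hence $\sum_k|e_k|\lesssim s_0/\sqrt s$. So $e_k$ and $e_{k+1}$ are both at most $s^{0.505}$ for all but $\lesssim(s_0/s)s^{-0.005}$ values of $k$. Call these $k$ \emph{efficient}.

Let $k\ge1$ be efficient, with $(k+2)s<r$, and let $j\in[s,2s]$. We have $\cc(2s-j)-(\tau_{(k+2)s}-\tau_{ks+j})\lesssim\sqrt s$, and so $\tau_{ks+j}-\tau_{ks}\le\cc j+3s^{0.505}$. Using \eqref{eq:conc} again,
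\begin{equation}\label{eq:efficient}
d(y_{ks},y_{ks+j})\le j+s^{0.51}.
\end{equation}

\emph{Step 2: few levels are exceptional.} Say that $j\in[s,2s]$ is \emph{exceptional} for a down slice $\CS$ if one of the following holds.
\begin{enumerate}
\item[(a)] $|\dep(\CS)-j|\le s^{0.9}$.
\item[(b)] $\dep(\CS)>j+s^{0.9}$, and a crossing of length at most $2w$ comes within $w$ of level $j$.
\item[(c)] Some vertex of level $j$ is within distance $j+s^{0.51}$ of the start of the base, but farther than $s^{0.55}$ from both sides. These distances are measured inside $\CS$.
\end{enumerate}
Under $\Sl$, the expected number of levels of type (a) is $O(s^{-1.1})$ by (S3). For type (b) it is $O(s\,w^2/s^{3.6})$ by Lemma~\ref{lem:width}. A level of type (c) is loose in the glued map. So by (S3), (S4) and Lemma~\ref{lem:loose}, their expected number is $\lesssim s^{-1.02}+sn^{-1/2}$, where the last term accounts for $V>n$. In total the expected number of exceptional levels is $\lesssim s^{-1.02}$.

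On each side of $\gamma$, list the slices of generation $ks$ starting from $\gamma$. Stop at the first one that is deeper than $3s$, if there is one. Let $N_k$ be the number of $j$ that are exceptional for some listed slice. The expected number of listed slices is $O(s^2)$. By Wald's identity, the conditional mean of $N_k$ given the faces outside generation $ks$ is $\lesssim s^{0.98}$. Also $N_k\le s+1$, and $N_k$ is determined by the faces outside generation $(k+3)s$. Azuma's inequality along each residue class of $k$ modulo $3$ gives, w.o.p.,
\[ \sum_{1\le k\le s_0/s}N_k\lesssim s_0s^{-0.02}+\sqrt{s_0s}.\]

\emph{Step 3: conclusion.} Let $k$ be as in Step 1. Suppose that $j$ is not exceptional for any listed slice and that $ks+j\notin\CB(w)$. Write $y=y_{ks+j}$. Since (a) fails, $\gamma$ runs along the sides of the same two listed slices at all levels within $w$ of $ks+j$. Since (b) fails and $d(y,\gamma_{ks+j})\le w$, the vertex $y$ belongs to one of them, say $\CS$.

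The path $\pi$ cannot enter generation $ks$ before it has reached level $ks$. So $y_{ks}$ is not an interior vertex of $\CS$, and a geodesic from $y_{ks}$ to $y$ has a last vertex $z$ on the boundary of $\CS$. Go from the start of the base of $\CS$ to $z$ along the boundary, and then follow this geodesic to $y$. The first part descends one level per step. By \eqref{eq:efficient}, the whole path has length at most $j+s^{0.51}$.

Since (c) fails, $y$ is within $s^{0.55}$ of a side of $\CS$. Since (b) fails, this is the side along $\gamma$. Hence $d(y,\gamma_{ks+j})\le2s^{0.55}$. The levels that we have not covered are counted in Steps 1 and 2, apart from $O(s)$ levels at the two ends. This proves \eqref{eq:iterate}. \qed

\section{Gaussian fluctuations}\label{sec:clt}

We now prove Theorem~\ref{thm:clt}. Let $\theta\in(0,0.1)$ be given by Proposition~\ref{prop:loc} with $\epsilon=0.1$. Put $\delta=\theta/1000$ and $\eta=\delta/100$, and write
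\[ X=D(f_0,v)-\cc\,r .\]
The following is a quantitative form of the central limit theorem.

\begin{proposition}\label{prop:clt}
There is $\sigma\in[0,\infty)$ such that for all $\xi\in\mathbf R$,
\[ \E_n\Big[\,\Big|\E_n\big[e^{i\xi X/\sqrt r}\,\big|\,r\big]-e^{-\sigma^2\xi^2/2}\Big|\,;\CE\Big]\le C(1+|\xi|^3)\,n^{-\eta/10}.\]
\end{proposition}

We first define the passage time across one band, then sum over bands, and then let the band height vary. Positivity of $\sigma$ is proved last.

\subsection{Passage time across a band}

Fix a large integer $h$, and put $s=\lfloor h^{1-20\delta}\rfloor$ and $k=\lceil h^{2+\eta}\rceil$. A \emph{block} is a down slice with its generation $h$ removed. It is \emph{tall} if the slice has depth greater than $h$. A \emph{window} is a sequence of $2k$ blocks, glued side by side from level $1$ on. Its \emph{axis} is the geodesic that separates the first $k$ blocks from the last $k$.

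A window is \emph{good} if each half contains a tall block, and if on each side the tall block nearest the axis has no crossing of length at most $h^{1-\theta}$ that meets a level in $[s/2,h-s/2]$. For independent blocks of law $\Sl$, (S3) and Lemma~\ref{lem:width} show that a window fails to be good with probability at most
\begin{equation}\label{eq:badwindow}
2e^{-k/(h+1)^2}+Ch^2\,h^{2-2\theta}/s^4\le h^{-\theta}.
\end{equation}

Give the dual edges of the window independent exponential lengths, and choose $A$ uniformly in $\{s,\dots,2s\}$. For a good window, take the Eden distance inside the window between the vertices of the axis at levels $A$ and $h-A$. Subtract $\cc(h-2A)$, and truncate the result to $[-h^{1/2+\eta^2},h^{1/2+\eta^2}]$. Call this $Y$, and put $Y=0$ if the window is not good. For independent blocks of law $\Sl$, define
\[ m_h=\E[Y]/h,\qquad\sigma_h^2=\Var(Y)/h .\]
These numbers depend on $h$ only. They satisfy $|m_h|\le h^{-1/2+\eta^2}$ and $\sigma_h^2\le h^{2\eta^2}$.

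\subsection{Reshuffling the bands}

\begin{lemma}\label{lem:sum}
Uniformly in $n^{1/4-2\delta}\le h\le n^{1/4-\delta}$,
\[ \E_n\Big[\,\Big|\E_n\big[e^{i\xi X/\sqrt r}\,\big|\,r\big]-e^{i\xi m_h\sqrt r-\sigma_h^2\xi^2/2}\Big|\,;\CE\Big]\le C(1+|\xi|^3)\,n^{-\eta/4}.\]
\end{lemma}

\begin{proof}
We work on $\CE$, where $K:=r/h$ satisfies $n^\delta\lesssim K\lesssim n^{2\delta}$. For $i\ge1$, \emph{band $i$} is the sequence of blocks of the slices of generation $ih$. Let $\CG$ be the $\sigma$-algebra generated by the part of $M$ outside generation $h$ and by the unordered collection of blocks in each band. Reordering the blocks within bands gives another map with the same weight, the same $V$ and the same $r$. So $r$ is $\CG$-measurable, and under $\p_n$, given $\CG$, the orders are independent and uniform.

Put $x=n^{1/4-\eta}$. Call band $i$ \emph{wide} if it has at least $x^2$ blocks and $(i+1)h<r$. By (S3), a generation with fewer than $x^2$ slices has a uniformly positive chance of dying out within $x+1$ further generations. So w.o.p.\ the levels outside wide bands are covered by $\lesssim1$ intervals of length $O(x)$.

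In a wide band, the last $k$ and the first $k$ blocks form a window. If it is good, its axis is part of $\gamma$. Let $Y_i$ be the variable $Y$ of this window, computed with the lengths $\omega$ and with an independent copy $A_i$ of $A$. Different bands use disjoint sets of dual edges. So the $Y_i$ are conditionally independent given $\CG$.

\emph{Step 1: conditional moments.} Under $\p$, the blocks of a band are i.i.d.\ given their number. The conditional mean given $\CG$ of a function of the window is therefore a $U$-statistic. In a wide band it is an average, over permutations, of means of
\[ J\ge(n^{1/4}/h)^2\,n^{-3\eta}\]
independent terms. So it obeys the Chernoff bounds for such means \cite[Section 5]{Hoe}. We apply this to the first two moments of $Y$ and to the indicator that the window is not good. W.o.p., for all wide bands,
\begin{gather*}
|\E_n[Y_i\mid\CG]-hm_h|\lesssim h^{1/2+\eta^2}J^{-1/2},\qquad|\Var(Y_i\mid\CG)-h\sigma_h^2|\lesssim h^{1+2\eta^2}J^{-1/2},\\
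\p_n[\text{window $i$ is not good}\mid\CG]\lesssim h^{-\theta}+J^{-1}.
\end{gather*}
Sum these bounds over the at most $K$ wide bands. The total error in the mean is at most $\sqrt r\,n^{-\delta/3}$, and the total error in the variance is at most $r\,n^{-\delta/3}$. All windows are good except with probability $n^{-\delta/3}$.

\emph{Step 2: additivity.} Let $\CB=\CB(n^{0.1})$. By Proposition~\ref{prop:loc}, $|\CB|\le n^{1/4-\theta/2}$ except with probability $n^{-\theta/2}$. Since $s\ge n^{1/4-8\delta}$, the \emph{cut levels} $ih+A_i$ and $(i+1)h-A_i$ then all avoid $\CB$, except with probability $O(n^{8\delta-\theta/2})$. Assume that this holds and that all windows are good. For cut levels $j<j'$, \eqref{eq:conc} gives
\begin{equation}\label{eq:cuts}
|\tau_{j'}-\tau_j-\cc(j'-j)|\lesssim\sqrt{j'-j}+n^{0.1}.
\end{equation}
The same holds with $0$ or $r$ in place of a cut level.

Let $j<j'$ be the two cut levels of a wide band. Consecutive levels outside $\CB$ differ by at most $|\CB|+1$. So by \eqref{eq:conc}, the part of $\pi$ between times $\tau_j$ and $\tau_{j'}$ stays within graph distance $\lesssim n^{1/4-\theta/2}$ of $\gamma_j,\dots,\gamma_{j'}$. This is much less than $h^{1-\theta}$. As the window is good, this neighborhood lies inside it. So does the short path from each end of this part of $\pi$ to $\gamma_j$ or $\gamma_{j'}$. Since $\pi$ is a geodesic, the Eden distance from $\gamma_j$ to $\gamma_{j'}$ inside the window differs from $\tau_{j'}-\tau_j$ by $\lesssim n^{0.1}$. By \eqref{eq:cuts}, the truncation in $Y_i$ has no effect.

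The levels that remain form at most $K$ intervals of length at most $4s$, and $\lesssim1$ intervals of length $\lesssim x$. Applying \eqref{eq:cuts} to each of them gives
\begin{equation}\label{eq:additive}
\Big|X-\sum_iY_i\Big|\lesssim Kn^{0.1}+K\sqrt s+\sqrt x\lesssim\sqrt r\,n^{-\eta/2}.
\end{equation}

\emph{Step 3: normal approximation.} Given $\CG$, replace the $Y_i$ one at a time by Gaussian variables with the same means and variances. This changes the characteristic function of $r^{-1/2}\sum_iY_i$ by at most $C|\xi|^3K^{-1/2}h^{3\eta^2}$.

The number $K'$ of wide bands satisfies $1-K'/K\lesssim n^{-\eta}$, and $\sigma_h^2\le n^{\eta^2}$. Moreover $|X|\lesssim\sqrt r$ by \eqref{eq:conc}. Comparing this with \eqref{eq:additive}, Step 1 and Chebyshev's inequality shows that
\begin{equation}\label{eq:meanbound}
|m_h|\,n^{1/8}\lesssim n^{\eta^2}.
\end{equation}
So we may replace $K'$ by $K$ in the mean and in the variance, at a cost $\lesssim n^{\eta^2-\eta}$. Collecting the errors and conditioning on $r$ proves the lemma.
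\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clt}]
Apply Lemma~\ref{lem:sum} to two heights $h,h'$ in the allowed range, with $\xi=n^{-2\eta^2}$. For some $r$ in the range of $\CE$, the two Gaussian characteristic functions then differ by $O(n^{-\eta/4})$. By \eqref{eq:meanbound} and $\sigma_h^2\le n^{\eta^2}$, both exponents are $o(1)$. Hence
\[ |\sigma_h^2-\sigma_{h'}^2|+n^{1/8}|m_h-m_{h'}|\le n^{-\eta/5}.\]
The ranges of $h$ for $n$ and $2n$ overlap, so we can sum this bound over dyadic multiples of $n$. It follows that $\sigma_h^2$ converges to a finite limit $\sigma^2$. We already know that $m_h\to0$. So for $h$ in the range of Lemma~\ref{lem:sum},
\[ |\sigma_h^2-\sigma^2|+n^{1/8}|m_h|\le Cn^{-\eta/5}.\]
Inserting this into Lemma~\ref{lem:sum} proves the proposition.
\end{proof}

\subsection{Positivity of the variance and proof of Theorem~\ref{thm:clt}}

Proposition~\ref{prop:clt} gives the convergence in Theorem~\ref{thm:clt}, including the independence of the two coordinates. It remains to show that $\sigma>0$. We project onto linear functions of the edge lengths, as in \cite{NP}. Localization makes this bound nearly sharp.

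Suppose that $\sigma=0$. By \eqref{eq:conc}, we may choose $\xi$ equal to a negative power of $\log n$ so that $|\xi X|\le\sqrt r$ w.o.p. Since $1-\cos y\ge y^2/3$ for $|y|\le1$, Proposition~\ref{prop:clt} gives
\begin{equation}\label{eq:smallvar}
\E_n[X^2;\CE]\lesssim n^{1/4-\eta/10}.
\end{equation}

Let $w=n^{\eta/100}$, and let $\mathcal T$ be the set of edges within distance $3w$ of $\gamma$. By Lemma~\ref{lem:vol}, $|\mathcal T|\lesssim rw^5$. Condition on $(M,v)$. For an exponential variable $\omega$ and a Lipschitz function $\psi$, we have $\E[(\omega-1)\psi(\omega)]=\E[\omega\psi'(\omega)]$. So the covariance of $X$ with $\omega_e$ is $\E[\omega_e\mathbf 1_{e\in\pi}]$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:varlower}
\Var(X\mid M,v)\ge\frac1{|\mathcal T|}\,\E\Big[\sum_{e\in\mathcal T\cap\pi}\omega_e\ \Big|\ M,v\Big]^2 .
\end{equation}

By Proposition~\ref{prop:loc}, with probability tending to one there are at least $r/(5w)$ levels $j\le r-2w$ outside $\CB(w)$ that are at least $2w$ apart. For each of them, follow $\pi$ from time $\tau_j$ until it reaches graph distance $w$ from $y_j$. These pieces of $\pi$ are disjoint and cross only edges of $\mathcal T$. Each has Eden length at least $w$, by \eqref{eq:conc}. So the sum in \eqref{eq:varlower} is at least $r/5$ with probability tending to one. Therefore
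\[ \E_n[X^2;\CE]\gtrsim n^{1/4}w^{-5}=n^{1/4-\eta/20}.\]
This contradicts \eqref{eq:smallvar}. \qed

\section{Open problems}\label{sec:open}

Our proof identifies $\sigma^2$ only as a limit of variances.

\begin{problem}
Compute $\sigma$.
\end{problem}

Theorem~\ref{thm:clt} concerns one pair of points. Theorem~\ref{thm:loc} suggests the following description of the joint law for several pairs, which we have not proved.

\begin{problem}
Show that, given the limiting Brownian map, the rescaled differences $D-\cc\,d$ for finitely many typical pairs are jointly Gaussian, with covariance $\sigma^2$ times the length of the common part of the two geodesics.
\end{problem}

Section~\ref{sec:conc} relies on the Markov property of Eden growth, and hence on the exponential law of the lengths.

\begin{problem}
Extend Theorems~\ref{thm:conc}--\ref{thm:loc} to other length distributions and to the graph distance on the dual map.
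\end{problem}

\end{document}
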